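\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ab}{\mathcal{A}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\sgrad}{sgrad}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Integrable geodesic flows on exotic spheres]
{Integrable geodesic flows on cohomogeneity one manifolds and exotic spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every homotopy $7$--sphere and every Kervaire sphere carries a
smooth Riemannian metric whose geodesic flow is completely integrable and has
zero topological entropy. The same holds for every closed manifold of
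cohomogeneity one, and for the quotients of products of such manifolds by freely
acting subgroups. These results follow from a gluing theorem for two disc bundles
with a common integrable boundary. The first integrals of the two halves are not
required to commute or to match.
\end{abstract}

\maketitle

\section{Introduction}

Let $Q$ be a closed Riemannian manifold of dimension $n$. Its geodesic flow is
the flow of $\sgrad H$ on $T^*Q$, where $2H$ is the squared norm of a covector.
We call the flow {\it completely integrable} if it has $n$ smooth first integrals
in involution which are independent on an open dense set. The basic question of
the subject is which manifolds admit such a metric \cite{BJ2}.

Much is known about obstructions. Analytic integrability makes the fundamental
group almost abelian \cite{T}. By the recent preprints \cite{CJ, LLZ} it also
makes the topological entropy vanish, and a simply connected manifold with a
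metric of zero entropy is rationally elliptic \cite{P1}. For smooth integrals,
vanishing of the entropy is a separate property \cite{BT}.

The supply of examples is much smaller. The simply connected ones are essentially
the homogeneous spaces and bi-quotients of compact Lie groups
\cite{Th, PS, Baz, BJ}, and Jovanovi\'c \cite{J} explained many of them by a
general theorem on Riemannian submersions. One of them is the exotic $7$--sphere
of Gromoll and Meyer \cite{PS, J}. However, no other exotic sphere is a
bi-quotient \cite{To, KZ}, and each dimension contains only finitely many
$2$--connected bi-quotients \cite{To}. To our knowledge, no other exotic sphere
was known to carry an integrable geodesic flow, or one of zero entropy.

The next natural class consists of the manifolds of cohomogeneity one. The simply
connected ones are unions of two homogeneous disc bundles, and they are
rationally elliptic \cite{GH}. Each half is easily made integrable, with the
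angular momentum around its zero section as an additional integral. The
difficulty is that the two angular momenta do not commute in general, and a
geodesic which visits both halves is twisted by each of them in turn. Paternain
and Spatzier \cite{PS} could glue the two halves of
$\mathbb{CP}^n\#\mathbb{CP}^n$ because the integrals can be matched in that case.
For the entropy of this gluing see \cite{P2}.

We prove that {\it every closed manifold of cohomogeneity one has an invariant
metric whose geodesic flow is completely integrable and has zero entropy, and
that both properties pass to all quotients by freely acting subgroups}
(theorem \ref{cohom}). With the descriptions of exotic spheres given in
\cite{GZ, GKS}, this covers {\it all $28$ oriented homotopy $7$--spheres and all
Kervaire spheres} (corollary \ref{spheres}).

The idea is to arrange that no geodesic feels both twists. We shape each disc
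bundle so that it returns all sufficiently steep geodesics exactly as a mirror
followed by an isometry would (section 3). Between the two bundles we put a neck
which only steep geodesics can pass. This gives a general gluing theorem
(section 4), which is applied in section 5. The integrals are produced from torus
actions, by the results of section 2.

\section{Torus actions and integrability}

All metrics, functions and actions are of class $C^\infty$. If a torus $T$ with
Lie algebra $\mathfrak t$ acts on a manifold, we write $\nu\cdot x$ for the value
at $x$ of the vector field generated by $\nu\in\mathfrak t$.

\begin{dfn}
A {\it toric domain} for $H$ is an open set $U\subset T^*Q$, together with a
symplectic action of a torus $T$ on $U$ and a smooth $T$--invariant map
$\nu:U\to\mathfrak t$, such that
$$
\sgrad H(x)=\nu(x)\cdot x,\qquad x\in U.
$$
A {\it toric decomposition} is a family of pairwise disjoint toric domains with
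dense union. It is {\it full} if the union has full measure.

Let a compact Lie group $A$ act symplectically, preserving $H$, on an open dense
flow-invariant set $W\subset T^*Q$. A toric domain is {\it $A$--invariant} if $U$
is an $A$--invariant subset of $W$, the actions of $A$ and $T$ commute, and $\nu$
is $A$--invariant.
\end{dfn}

A symplectic torus action on an open subset of $T^*Q$ preserves a primitive of
the symplectic form $\omega$, obtained by averaging. Hence it has an invariant
moment map, and its orbits are isotropic. In particular, a function whose
Hamiltonian vector field is tangent to the orbits is invariant.

The first lemma uses Brailov's way of patching local integrals, as in
\cite{BJ, J}. We give the proof in order to keep track of the measure.

\begin{lem}\label{patch}
If $H$ has a toric decomposition, then the geodesic flow is completely
integrable. If the decomposition is full, the integrals can be chosen independent
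on an open set of full measure.
\end{lem}

\begin{proof}
Pass to connected components, divide each torus by the kernel of its action, and
discard the non-principal orbits, which form a closed null subset of each domain.
The actions are now free. By Nekhoroshev's theorem \cite{N}, each orbit has a
neighborhood with canonical coordinates
$(I_i,\varphi_i \bmod 2\pi,p_j,q_j)$, $i\le r$, $j\le n-r$, in which the orbits
are the level sets of $(I,p,q)$.

Up to a null set, each orbit space $U/T$ is a countable disjoint union of open
subsets of such charts $(I,p,q)$. By Vitali's covering theorem it is therefore,
up to a null set, a countable disjoint union of closed round coordinate balls.
Let $\OO_\alpha$ be the preimages of all these balls.

Centre the coordinates of a given ball at the origin, and let $\rho$ be its
radius. The $n$ functions $I_i^2$ and $p_j^2+q_j^2$, which we call
$h_1,\dots,h_n$, are commuting integrals. Put $s=\sum h_i$ and
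$$
f_i^\alpha=\zeta(s)\,h_i,\qquad \zeta(s)=\exp\bigl(-1/(\rho^2-s)\bigr)
\quad (s<\rho^2),
$$
and extend $f^\alpha_i$ by zero to $T^*Q$. The Jacobian of $(f_i^\alpha)$ with
respect to $(h_i)$ is $\zeta^n\,(1-s(\rho^2-s)^{-2})$. So the $f_i^\alpha$ are
independent on an open subset of full measure in $\OO_\alpha$. For sufficiently
small $\varepsilon_\alpha>0$ the series
$f_i=\sum_\alpha\varepsilon_\alpha f_i^\alpha$ converge with all derivatives, and
their sums are the required integrals.
\end{proof}

We need a converse which respects a given symmetry. It rests on the principle
that the closures of generic trajectories are intrinsic to the flow, which is
also used in \cite{Bo, J, Z}.

\begin{lem}\label{equiv}
If the geodesic flow is completely integrable, then for all $A$ and $W$ as in
definition 1 there is a toric decomposition into $A$--invariant domains.
\end{lem}

\begin{proof}
Take a maximal family of disjoint $A$--invariant toric domains. Let $W'$ be the
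complement in $W$ of the closure of their union. This open set is invariant under
$A$ and under the flow. Suppose that it is not empty.

By Liouville's theorem there is a domain of action-angle variables all of whose
tori meet $W'$. Let $T$ be its torus and $\nu$ its frequency map. If the
differential of a non-trivial character of $T$ annihilates $\nu$ on an open set
of actions, restrict to that set and replace $T$ by the identity component of the
kernel of the character. This can happen at most $n$ times. After that, by
Baire's theorem, the {\it non-resonant} points, whose trajectories are dense in
their $T$--orbits, form a dense set. Fix a non-resonant point $x\in W'$. The
orbit $Tx$ is a minimal set of the flow, so it lies in $W'$. Let
$\OO_0=T\times B_0\subset W'$ be a tubular neighborhood of $Tx$, with $B_0$ a
ball.

Let $A_x$ be the subgroup of $A$ which preserves $Tx$. By minimality, all other
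elements of $A$ move $Tx$ off itself. By compactness there are a tubular
neighborhood $\mathcal N$ of $A_x$ in $A$ and a smaller tube $\OO=T\times B$
around $Tx$ such that
$$
a\OO\subset\OO_0\quad (a\in\mathcal N),\qquad
a\OO\cap\OO=\emptyset\quad (a\notin\mathcal N).
$$

We claim that each $a\in\mathcal N$ commutes with $T$ on $\OO$. Let $E_a$ be the
endomorphism of $T$ defined by the action of $a:\OO\to\OO_0$ on fundamental
groups. If $y\in\OO$ is non-resonant, then $a$ maps $Ty$ into $Tay$. Thus
$$
a(\theta y)=E_a(\theta)\exp(u(\theta))\,ay,\qquad\theta\in T,
$$
where $u:T\to\mathfrak t$ is continuous and vanishes at the identity. As $a$
commutes with the flow, $u(\exp s\nu(y))=s\,(\nu(ay)-E_a\nu(y))$ for all
$s\in\R$. Since $u$ is bounded, we get $\nu(ay)=E_a\nu(y)$, and then $u=0$. By
density, $a(\theta y)=E_a(\theta)ay$ for all $y\in\OO$. For $a\in A_x$ we have
$E_a\nu(x)=\nu(x)$, so $E_a$ is the identity, because $x$ is non-resonant. By
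homotopy invariance the same holds for all $a\in\mathcal N$. This proves the
claim.

The formulas $\theta(ay)=a(\theta y)$ and $\nu(ay)=\nu(y)$, for $a\in A$ and
$y\in\OO$, are therefore unambiguous. They make $A\OO\subset W'$ an
$A$--invariant toric domain, which contradicts maximality.
\end{proof}

\section{Mirror caps}

In polar coordinates, the Euclidean Hamiltonian is $\frac12(p^2+J^2/t^2)$, where
$t$ is the radius and $J$ is the length of the angular momentum. We replace
$1/t^2$ by a function which vanishes for large $t$ and gives prescribed
scattering to steep rays. The tool is Abel's integral equation, as in the theory
of Luneburg lenses and of Zoll surfaces of revolution \cite{Lu, Be1}.

\begin{lem}\label{profile}
There are numbers $\ell,u_0>0$ and a smooth function $a$ on $(0,\infty)$ with the
following properties.
\begin{enumerate}
\item[(i)] $a(t)-t^{-2}$ extends to a smooth even function on $\R$.
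\item[(ii)] $a'<0$ on $(0,\ell)$, and $a=0$ on $[\ell,\infty)$.
\item[(iii)] For all $u\ge u_0$, with both integrals taken over
$\{t<\ell:\ a(t)<u\}$,
$$
\int\frac{dt}{\sqrt{u-a(t)}}=\frac{\ell}{\sqrt u},\qquad
\int\frac{a(t)\,dt}{\sqrt{u-a(t)}}=\frac\pi2 .
$$
\end{enumerate}
\end{lem}

\begin{proof}
For a locally integrable function $f$ on $[0,\infty)$ put
$\Ab f(s)=\int_0^sf(u)(s-u)^{-1/2}du$. Then $\Ab(u^{-1/2})=\pi$ and
$\Ab\Ab f(s)=\pi\int_0^sf$.

Start with any smooth function $a_0$ which equals $t^{-2}$ on $(0,1]$ and
satisfies (ii) with $\ell=2$. Let $r_0:[0,\infty)\to(0,2]$ be its inverse, and
put
$$
f_0(u)=2u^{-1/2}+\Ab r_0'(u),\qquad\text{so that}\qquad \Ab f_0=\pi r_0 .
$$
For $u>1$, the substitution $s=a_0(t)$ in $\Ab r_0'$ gives
$$
f_0(u)=u^{-1/2}\Bigl(2-\sqrt{1-1/u}-\int_1^2\frac{dt}{\sqrt{1-a_0(t)/u}}\Bigr).
$$
The bracket is an analytic function of $1/u$ which vanishes at $1/u=0$.

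We now cut off the tail of $f_0$. Let $\chi$ be smooth, equal to $0$ on $[0,1]$
and to $1$ on $[2,\infty)$. For $R\ge2$ put
$$
e(u)=\chi(u/R)f_0(u),\qquad f=f_0-e,\qquad
r=\tfrac1\pi\Ab f=r_0-\tfrac1\pi\Ab e .
$$
The function $e$ vanishes on $[0,R]$, and $|e|\le cu^{-3/2}$,
$|e'|\le cu^{-5/2}$ with $c$ independent of $R$. In particular $r=r_0$ on
$[0,R]$. For $s\ge R$, integration by parts on $[0,s/2]$ gives
$$
(\Ab e)'(s)=\Ab e'(s)=\frac{e(s/2)}{\sqrt{s/2}}
-\frac12\int_0^{s/2}\frac{e(u)\,du}{(s-u)^{3/2}}
+\int_{s/2}^s\frac{e'(u)\,du}{\sqrt{s-u}} .
$$
Each of the three terms is $O(R^{-1/2}s^{-3/2})$, while
$r_0'(s)=-\frac12s^{-3/2}$. Fix $R$ so large that $r'(s)\le-\frac14s^{-3/2}$ for
$s\ge R$. Then $r'<0$ on $(0,\infty)$.

Since $f$ vanishes on $[2R,\infty)$, for $s>2R$ we have
$$
r(s)=s^{-1/2}F(1/s),\qquad
F(x)=\frac1\pi\int_0^{2R}\frac{f(u)\,du}{\sqrt{1-ux}} .
$$
The function $F$ is analytic near $0$, and the bound on $r'$ shows that
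$m=F(0)$ is positive. Put $\ell=2/m$. Then $r/m$ is a decreasing diffeomorphism
of $(0,\infty)$ onto $(0,\ell)$. Let $a$ be its inverse, extended by zero. Near
$\ell$ we have $a(t)=a_0(mt)$, so $a$ is smooth and satisfies (ii). Near $t=0$,
the function $\rho=a^{-1/2}$ solves $t=\rho F(\rho^2)/m$. It is therefore an odd
analytic function of $t$ with derivative $1$ at $0$, which gives (i).

Denote the first integral in (iii) by $I(u)$. For every $u>0$,
$$
I(u)=-\frac{\Ab r'(u)}m=-\frac{\Ab r_0'(u)-e(u)}m
=\frac{\ell}{\sqrt u}-\frac{f(u)}m .
$$
For $u\ge u_0=2R$ this equals $\ell/\sqrt u$. Since $\int f=\pi m$, for such $u$
we also get
$$
\int\sqrt{u-a(t)}\,dt=\frac12\int_0^uI=\ell\sqrt u-\frac\pi2 .
$$
The second integral in (iii) is $uI(u)$ minus this one, that is, $\pi/2$.
\end{proof}

The function $a$ is fixed from now on. We use it in the fibres of the following
disc bundles.

\begin{dfn}
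Let $N$ be a closed Riemannian manifold. A {\it filling} of $N$ consists of
\begin{itemize}
\item a closed Riemannian manifold $P$ with a free isometric action of a compact
Lie group $K$;
\item an orthogonal representation of $K$ on a space $V\ne0$ which is transitive
on the unit sphere $S$;
\item an isometry between $N$ and $P/K_0$ with the submersion metric, where $K_0$
is the stabilizer of a point of $S$.
\end{itemize}
Then $N=P\times_KS$ is the boundary of the disc bundle $P\times_KD$, where $D$ is
the unit ball of $V$.
\end{dfn}

\begin{example}\label{round}
Every Riemannian submersion $N\to B$ whose fibres are totally geodesic round
spheres gives a filling. Indeed, its metric is a connection metric for the
structure group $K=O(V)$ \cite[chapter 9]{Be2}. One takes for $P$ the principal
bundle, with the connection metric defined by a suitably scaled bi-invariant
metric on $K$.
\end{example}

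Given a filling, $T^*N$ is the symplectic reduction of $T^*P\times T^*S$ by $K$
at zero. If $z\in T^*N$ is represented by $(\xi,\eta)$, put
$$
C(z)=|\xi|^2,\qquad J(z)=|\eta| .
$$
By the definition of the submersion metric, $C/2$ is the geodesic Hamiltonian of
$N$. We denote its flow by $\gamma^s$. It is induced by a flow on the factor
$T^*P$. The flow $\psi^\theta$ of $J$ on $\{J>0\}$ is induced by the unit speed
geodesic flow on the factor $T^*S$. It is thus a circle action which preserves
$C$, and
\begin{equation}\label{anti}
\psi^\pi=w,
\end{equation}
where $w$ is the cotangent lift of the involution $[x,v]\mapsto[x,-v]$ of $N$.
The map $w$ preserves $C$, so this involution is an isometry. If $\dim V=1$, then
$J\equiv0$. Otherwise $\{J=0\}$ is a proper subbundle of $T^*N$.

The complement of the zero section in $P\times_KV$ is $N\times(0,\infty)$, with
$t=|v|$ as the second coordinate. Let $p$ be the momentum conjugate to $t$, and
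consider the positive definite form
\begin{equation}\label{cap}
2H=p^2+C+a(t)J^2 .
\end{equation}
As in Cheeger's construction \cite{Ch}, it is obtained by reduction, namely from
the function
\begin{equation}\label{lift}
|\xi|^2+|\eta|^2+\bigl(a(|v|)-|v|^{-2}\bigr)\,|v\wedge\eta|^2,
\qquad \xi\in T^*P,\quad (v,\eta)\in T^*V .
\end{equation}
By (i), the function (\ref{lift}) is smooth, and it is positive definite at
$v=0$. So (\ref{cap}) defines a smooth Riemannian metric on all of $P\times_KV$.
The functions $C=|\xi|^2$ and $J^2=|v\wedge\eta|^2$ are smooth integrals of its
geodesic flow. We call the region $t\le\ell$ the {\it cap}.

\begin{lem}\label{mirror}
Every trajectory with $2H>C$ leaves the cap in finite time, in both time
directions. Suppose that a trajectory enters the cap at the point
$(z,\ell,-p)$, where $p>0$ and
$$
p^2\ge u_0J(z)^2 .
$$
Then it leaves after time $2\ell/p$, at the point
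$(\gamma^{2\ell/p}wz,\ell,p)$.
\end{lem}

\begin{proof}
Let $J>0$. The radial motion is governed by the potential $\frac12a(t)J^2$, and
$\dot t^2=J^2(u-a(t))$ with $u=(2H-C)/J^2>0$. By (ii) there is a single,
non-degenerate turning point, so the time spent in the cap is finite. Since
$\dot z=\sgrad(C/2)+aJ\sgrad J$, a passage of duration $s$ changes $z$ by
$\gamma^s\psi^\theta$, where
$$
s=\frac2J\int\frac{dt}{\sqrt{u-a}},\qquad
\theta=2\int\frac{a\,dt}{\sqrt{u-a}} .
$$
At the entrance $u=p^2/J^2$. If $u\ge u_0$, then $s=2\ell/p$ and $\theta=\pi$ by
(iii), and (\ref{anti}) applies.

Let $J=0$. The last term of (\ref{lift}) vanishes to second order on
$\{v\wedge\eta=0\}$. Hence $v$ runs along a diameter with constant speed
$\sqrt{2H-C}$, while $\xi$ follows the geodesic flow of $P$. This gives the same
conclusion.
\end{proof}

\section{The main theorem}

Take two fillings of the same Riemannian manifold $N$, marked by the signs $-$
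and $+$. No relation between them is assumed. Let
$$
M=(P_-\times_{K_-}D_-)\cup_N(P_+\times_{K_+}D_+).
$$
Put $b=\ell+1$. We identify the complement of the two zero sections in $M$ with
$N\times(0,2b)$, the radial coordinates of the two bundles being $t$ and $2b-t$.

The functions $J_\pm^2$ are quadratic forms on the fibres of $T^*N$. Choose
$\kappa>0$ with
\begin{equation}\label{kappa}
J_\pm^2\le\kappa C,
\end{equation}
and put $\Lambda=1+\kappa u_0$. Let $\beta$ be a smooth function such that
$$
\beta(2b-t)=\beta(t),\qquad \beta=1\ \text{ for } t\le\ell,\qquad
\beta'>0\ \text{ on }(\ell,b),\qquad\beta(b)=\Lambda .
$$
We define a metric on $M$ by
\begin{equation}\label{metric}
2H=p^2+\beta(t)\,C+a(t)J_-^2+a(2b-t)J_+^2 .
\end{equation}
On the two caps $t\le\ell$ and $t\ge2b-\ell$ this is the metric (\ref{cap}), so
it is smooth on $M$. Between the caps it is a warped product with a neck at
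$t=b$.

\begin{thm}\label{main}
If the geodesic flow of $N$ is completely integrable, then so is the geodesic
flow of the metric {\rm(\ref{metric})} on $M$. If the geodesic flow of $N$ has
zero topological entropy, then so does that of $M$.
\end{thm}

\begin{proof}
{\it Step 1: the return maps.}
The function $C$ is a smooth integral on all of $T^*M$, and $2H\ge\beta C\ge C$.
Consider the open invariant sets
\begin{gather*}
X_0=\{\Lambda C<2H\},\\
X_-=\{C<2H<\Lambda C,\ t<b\},\qquad X_+=\{C<2H<\Lambda C,\ t>b\}.
\end{gather*}
The complement of their union is the null set $\{2H=C\}\cup\{2H=\Lambda C\}$. The
hypersurfaces
$$
\Sigma_-=\{t=\ell,\ p>0\},\qquad\Sigma_+=\{t=2b-\ell,\ p<0\}
$$
are transverse to the flow. They have coordinates $(z,p)$ with $z\in T^*N$, and
$2H=p^2+C$ on them. Between the caps we have $p^2=2H-\beta C$ and
$\dot z=\beta\sgrad(C/2)$.

In $X_0$ the momentum $p$ does not vanish between the caps. So each trajectory
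travels back and forth from one cap to the other. When it enters a cap,
(\ref{kappa}) gives
$$
p^2=2H-C>(\Lambda-1)C\ge u_0J_\pm^2 .
$$
Thus lemma \ref{mirror} applies at every visit to either cap. As $w_\pm$ commute
with $\gamma^s$, the first return map of $\Sigma_-\cap X_0$ is
\begin{equation}\label{R0}
R(z,p)=(\gamma^{\sigma}w_-w_+z,\ p).
\end{equation}
Here $\sigma$ and the return time $\tau$ are smooth functions of $p$ and $C(z)$.

In $X_-$ each trajectory oscillates between the first cap and the non-degenerate
turning point $t\in(\ell,b)$ given by $\beta(t)C=2H$. It never reaches the second
cap, so $J_-$ is constant along it. If $\dim V_-\ge2$, we discard the invariant
null set $\{J_-=0\}$. The first return map of $\Sigma_-$ is then
\begin{equation}\label{R1}
R(z,p)=(\gamma^{\sigma}\psi_-^{\theta}z,\ p).
\end{equation}
Now $\sigma$, $\theta$ and $\tau$ are smooth functions of $p$, $C(z)$ and
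$J_-(z)$, because they are determined by the motion of $(t,p)$, which depends
smoothly on these parameters. If $\dim V_-=1$, then (\ref{R1}) holds with $w_-$
in place of $\psi_-^\theta$, by lemma \ref{mirror}. The set $X_+$ is treated in
the same way, with $\Sigma_+$.

In each case, then, $R$ differs from $\gamma^\sigma$ by an element of a compact
abelian Lie group $A$ which acts symplectically on an open set $W\subset T^*N$ of
full measure and preserves $C$. For $X_0$, the group $A$ is the closure of the
cyclic group generated by $w_-w_+$ in the isometry group of $N$, and $W=T^*N$.
For $X_\pm$ it is the circle $\psi_\pm$ on $W=\{J_\pm>0\}$, or the group
$\{1,w_\pm\}$ on $W=T^*N$ if $\dim V_\pm=1$.

\smallskip

{\it Step 2: the torus actions.}
Assume that the flow of $N$ is completely integrable. Fix one of the three sets
$X$, with its section $\Sigma$ and its group $A$. By lemma \ref{equiv}, the
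Hamiltonian $C/2$ has a toric decomposition into $A$--invariant domains. Let $U$
be one of them, with torus $T$ and map $\nu$. Let $A^0$ be the identity component
of $A$, and put
$$
T'=T\times A^0,\qquad m=|A/A^0|,\qquad
\Sigma_U=\{(z,p)\in\Sigma\cap X:\ z\in U\}.
$$
The function $C$ is invariant under $T\times A$. So is $J_\pm$ when $A$ is the
circle $\psi_\pm$, by the observation after definition 1. Hence $\Sigma_U$ is
invariant under $T'$ and $R$, and $R$ commutes with $T'$. By (\ref{R0}) and
(\ref{R1}),
\begin{equation}\label{Rm}
R^m(y)=\exp(\mu(y))\,y,\qquad y\in\Sigma_U,
\end{equation}
for a smooth map $\mu$ into the Lie algebra of $T'$. Its first component is
$m\sigma\nu$. Its second component is $\theta$ when $A$ is the circle
$\psi_\pm$, and is constant in the other cases. Both $\mu$ and $\tau$ are
invariant under $T'$ and $R$.

Let $\widehat U\subset T^*M$ be the union of the trajectories through $\Sigma_U$.
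This open set is the suspension
$$
\widehat U=(\Sigma_U\times\R)/\bigl((y,s+\tau(y))\sim(Ry,s)\bigr).
$$
The torus $T'$ acts on it through the first factor, commuting with the flow and
preserving $H$. In these coordinates $\omega$ is the sum of the symplectic form
of $T^*N$ and $\pm dH\wedge ds$, so the action is symplectic. Let $\Phi$ be its
invariant moment map. It is a first integral, since $H$ is $T'$--invariant.

Extend $\mu$ and $\tau$ to $\widehat U$ as first integrals, and put
$$
Y(x)=m\tau(x)\sgrad H(x)-\mu(x)\cdot x .
$$
By (\ref{Rm}), the time one map of $Y$ is the identity. So $Y$ generates a circle
action, which commutes with $T'$. We check that this action is symplectic. Up to
sign, $i_Y\omega=m\tau\,dH-\langle\mu,d\Phi\rangle$, and the functions $\tau$,
$H$, $\mu$, $\Phi$ are all invariant under the flow of $Y$. Hence so is
$L_Y\omega=d\,i_Y\omega$, and the time $s$ map pulls $\omega$ back to
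$\omega+sL_Y\omega$. Taking $s=1$, we find $L_Y\omega=0$.

Thus $\widehat U$ is a toric domain for $H$, with torus $T'\times S^1$ and map
$(\mu,1)/(m\tau)$. The sets $\Sigma_U$ are disjoint and $R$--invariant, and their
union is dense in $\Sigma\cap X$. So the domains $\widehat U$, taken over all $U$
and over the three sets $X$, form a toric decomposition. Lemma \ref{patch} now
gives the first assertion.

\smallskip

{\it Step 3: the entropy.}
Assume that the flow of $N$ has zero entropy. By homogeneity, $\gamma^s$ then has
zero entropy on every level of $C$. By the variational principle, it is enough to
show that every ergodic invariant probability measure on $\{2H=1\}$ has zero
entropy. The integral $C$ is almost everywhere constant for such a measure.

Suppose that the measure is carried by $X_0$ or by $X_\pm$. In the latter case
$J_\pm$ is almost everywhere constant too. On the corresponding level set, the
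flow is the suspension, with constant return time, of a map $\alpha\gamma^\sigma$
of a compact subset of $T^*N$. Here $\sigma$ is constant, and $\alpha$ is
$w_-w_+$, or $\psi_\pm^\theta$ with constant $\theta$, or $w_\pm$ if $J_\pm=0$.
The map $\alpha$ commutes with $\gamma^\sigma$. It belongs to a compact group, so
it preserves some distance function. Hence $\alpha\gamma^\sigma$ has the same
entropy as $\gamma^\sigma$, which is zero.

On $\{2H=\Lambda C\}$, a trajectory with $t\ne b$ visits one cap once and tends
to $t=b$ in both time directions. It is not recurrent. So an invariant measure on
this level is carried by $\{t=b,\ p=0\}$, where the flow is $\gamma^{\Lambda s}$.

On $\{2H=C\}$ the function $2H-C$ attains its minimum, so
$\sgrad H=\sgrad(C/2)$ and $t$ is constant along trajectories. For $0<t<2b$ the
flow is a restriction of $\gamma^s$. For $t=0$ or $t=2b$ it is the geodesic flow
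of $P_\pm/K_\pm$, which is a factor of the restriction of $\gamma^s$ to
$\{J_\pm=0\}$. The entropy is zero in all cases.
\end{proof}

\begin{remark}\label{full}
If the three decompositions of $T^*N$ used in step 2 are full, then so is the
resulting decomposition of $T^*M$. The integrals on $T^*M$ are then independent
on an open set of full measure.
\end{remark}

The construction commutes with submersions. Let a compact group $\Gamma$ act on
$P_-$ and $P_+$ by isometries which commute with $K_\pm$ and induce the same
action on $N$. Then $\Gamma$ acts on $M$ and preserves the metric (\ref{metric}).

\begin{cor}\label{quot}
Let a closed subgroup $L\subset\Gamma$ act freely on $M$. If the geodesic flow of
the submersion metric on $N/L$ is completely integrable, or has zero entropy,
then the same is true for the submersion metric on $M/L$.
\end{cor}

\begin{proof}
Since $L$ acts freely on the zero sections $P_\pm/K_\pm$, the groups
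$L\times K_\pm$ act freely on $P_\pm$. So $(P_\pm/L,K_\pm,V_\pm)$ are two
fillings of $N/L$, and their union is $M/L$. The functions $C$ and $J_\pm$ of
these fillings, and the Hamiltonian of the submersion metric on $M/L$, are
obtained from the original ones by restriction to the covectors which annihilate
the $L$--orbits. Hence (\ref{kappa}) holds with the same $\kappa$, and the
submersion metric has the form (\ref{metric}). Theorem \ref{main} applies to it.
\end{proof}

\section{Cohomogeneity one manifolds and exotic spheres}

Let $G$ be a compact connected Lie group with a bi-invariant metric, and let a
closed subgroup $L\subset G\times G$ act freely on $G$ by two-sided translations.
We identify $T^*G$ with $G\times\g$ by left translations. The geodesic flow is
$(g,\xi)\mapsto(g\exp s\xi,\xi)$. It is isometric for each fixed $\xi$, so it has
zero entropy. The geodesic flow of the bi-quotient $G/L$ is a factor of a
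subsystem, so it has zero entropy as well.

The integrability of this flow is due to Bolsinov and Jovanovi\'c \cite{BJ}. We
need it in a form given by the torus actions of Guillemin and Sternberg
\cite{GS}. Let $\lambda(\xi)$ be the point of a fixed closed Weyl chamber which
is conjugate to $\xi$. The map $\lambda$ is invariant under $G\times G$, so it
descends to $T^*(G/L)$. For an open face $\sigma$ of the chamber, let $U_\sigma$
be the interior of $\lambda^{-1}(\sigma)$ in $T^*(G/L)$. Let $G_\sigma$ be the
common stabilizer of the points of $\sigma$, and $T_\sigma$ the identity
component of its centre. The Lie algebra $\mathfrak t_\sigma$ is the span of
$\sigma$.

\begin{lem}\label{biq}
On $U_\sigma$, the map $\lambda$ is the moment map of an action of $T_\sigma$,
which is induced by a motion in $G\times\g$ with constant $\xi$. The sets
$U_\sigma$ form a full toric decomposition for the geodesic flow of $G/L$, with
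$\nu=\lambda$.
\end{lem}

\begin{proof}
The horizontal covectors form an analytic submanifold of $G\times\g$, and the
sets $\Ad_G\sigma$ are semi-algebraic. So the conditions $\lambda\in\sigma$ cut
this submanifold into finitely many semi-analytic sets, and each of these differs
from its interior by a null set. Thus $\bigcup U_\sigma$ has full measure.

Let $Z\in\mathfrak t_\sigma$. Near a point of $\sigma$, the Lie algebra of
$G_\sigma$ is a slice for the adjoint action. The $G_\sigma$--invariant function
$\langle\,\cdot\,,Z\rangle$ on the slice extends to a smooth $\Ad$--invariant
function $F$ near the orbit. At the points $\xi=\Ad_k\lambda$ with
$\lambda\in\sigma$ we have $F=\langle\lambda,Z\rangle$ and $\nabla F=\Ad_kZ$. The
Hamiltonian flow of the bi-invariant function $F(\xi)$ through such points is
$$
(g,\xi)\mapsto(gk\exp(sZ)k^{-1},\xi).
$$
After reduction by $L$, these flows define the action of $T_\sigma$. For
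$Z=\lambda$ we get the geodesic flow.
\end{proof}

\begin{thm}\label{cohom}
Let compact connected Lie groups $G_i$ act on closed connected manifolds $Q_i$
with cohomogeneity at most one, $i=1,\dots,k$. Put $G=G_1\times\dots\times G_k$
and $Q=Q_1\times\dots\times Q_k$. Then $Q$ has a smooth $G$--invariant metric
with the following property. For every closed subgroup $L\subset G$ which acts
freely on $Q$, the geodesic flow of the submersion metric on $Q/L$ is completely
integrable and has zero topological entropy.

If $k=1$, the integrals can be chosen independent on an open set of full measure.
\end{thm}

\begin{proof}
The orbit space of $Q_i$ is a point, a circle or an interval. If it is a circle,
then $Q_i$ is the mapping torus of an equivariant diffeomorphism of an orbit.
These diffeomorphisms form a compact Lie group, every component of which contains
an element of finite order. So we may take the diffeomorphism to have finite
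order, and the action then extends to a transitive action of $G_i\times S^1$.
After enlarging $G$, we may therefore assume that either $Q_i=G_i/K_0$, or
\begin{equation}\label{diagram}
Q_i=(G_i\times_{K_-}D_-)\cup_{G_i/K_0}(G_i\times_{K_+}D_+),
\end{equation}
where $K_0\subset K_\pm\subset G_i$ and $K_\pm$ acts linearly on the disc
$D_\pm$, with $\partial D_\pm=K_\pm/K_0$ (see \cite{GZ}).

For $j=0,\dots,k$ put
$$
Y_j=Q_1\times\dots\times Q_j\times G_{j+1}\times\dots\times G_k,\qquad
\Gamma_j=G\times(G_{j+1}\times\dots\times G_k).
$$
The first factor of $\Gamma_j$ acts on $Y_j$ from the left, and the second by
right translations. We construct by induction a $\Gamma_j$--invariant metric on
$Y_j$ such that every quotient by a freely acting closed subgroup of $\Gamma_j$
has a completely integrable geodesic flow of zero entropy. The case $j=k$ is the
theorem. For $j=0$ we take a bi-invariant metric and use lemmas \ref{biq} and
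\ref{patch}.

Suppose that $Y_j$ has such a metric. If $Q_{j+1}=G_{j+1}/K_0$, we give
$Y_{j+1}=Y_j/K_0$ the submersion metric. Otherwise, let $K_\pm\subset G_{j+1}$ be
as in (\ref{diagram}), acting on $P_\pm=Y_j$ from the right. This defines two
fillings of $N=Y_j/K_0$, whose union is $Y_{j+1}$. We give $Y_{j+1}$ the metric
(\ref{metric}). It is invariant under $\Gamma_{j+1}$, since this group commutes
with $K_\pm$. If $L\subset\Gamma_{j+1}$ acts freely on $Y_{j+1}$, then
$L\times K_0\subset\Gamma_j$ acts freely on $Y_j$, with quotient $N/L$. The
induction hypothesis and corollary \ref{quot} complete the step.

Finally, let $k=1$. The homogeneous case is covered by lemmas \ref{biq} and
\ref{patch}. In the case (\ref{diagram}), $N/L$ is the bi-quotient
$L\backslash G/K_0$. The maps $\psi_\pm^\theta$ and $w_\pm$ come from the second
factor of $T^*G\times T^*S_\pm$, so they preserve $\lambda$. Hence each of the
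three groups $A$ preserves $\lambda$ and commutes with the tori $T_\sigma$. These
tori preserve the corresponding set $W$, because $J_\pm$ depend only on $\xi$.
The sets $U_\sigma\cap W$ thus form a full decomposition into $A$--invariant
toric domains, and remark \ref{full} applies.
\end{proof}

\begin{cor}\label{spheres}
Every homotopy $7$--sphere and every Kervaire sphere has a smooth Riemannian
metric whose geodesic flow has zero topological entropy and is completely
integrable, with integrals independent on an open set of full measure.
\end{cor}

\begin{proof}
Goette, Kerin and Shankar \cite{GKS}, extending the work of Grove and Ziller
\cite{GZ} on Milnor spheres, proved that every homotopy $7$--sphere is
diffeomorphic to a quotient $Q^{10}/L$. Here $Q^{10}$ is a closed cohomogeneity
one manifold of the group $S^3\times S^3\times S^3$, and the subgroup
$L=\{1\}\times\Delta S^3$ acts freely on it.

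The Kervaire sphere of dimension $2m-1$, for odd $m\ge3$, is the Brieskorn
manifold
$$
z_0^3+z_1^2+\dots+z_m^2=0,\qquad |z_0|^2+\dots+|z_m|^2=1,
$$
on which $SO(2)\times SO(m)$ acts with cohomogeneity one (see \cite{GZ, GVWZ}).
In both cases we apply theorem \ref{cohom} with $k=1$.
\end{proof}

The Kervaire spheres of dimensions $9,17,25,\dots$ are exotic \cite{GZ}, so we
obtain exotic examples in infinitely many dimensions. They have no metric of
non-negative curvature invariant under the above action \cite{GVWZ}.

\begin{example}
Every principal $(S^3\times S^3)$--bundle $P$ over $S^4$ has a cohomogeneity one
action of a group which contains the structure group \cite{GZ}. Every linear
sphere bundle over $S^4$ has the form $(P\times S^{m})/(S^3\times S^3)$, and
$P\times S^m$ again has cohomogeneity one. So all these sphere bundles carry
completely integrable geodesic flows of zero entropy. For $m=3$ they represent
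infinitely many homotopy types of $2$--connected $7$--manifolds, only finitely
many of which contain a bi-quotient \cite{To}.
\end{example}

\begin{example}
Let $N$ be a round sphere. By example \ref{round}, each Hopf fibration of $N$
gives a filling, which is the complement of a ball in a real, complex,
quaternionic or octonionic projective space. A filling can also be composed with
a reflection of $N$. By theorem \ref{main}, the connected sum of any two compact
rank one symmetric spaces of the same dimension, with any orientations, carries a
completely integrable geodesic flow of zero entropy. This includes
$$
\mathbb{OP}^2\#\mathbb{OP}^2,\qquad\mathbb{CP}^8\#\mathbb{OP}^2,\qquad
\mathbb{HP}^4\#\mathbb{OP}^2,\qquad\mathbb{CP}^{4m}\#\mathbb{HP}^{2m},
$$
which are not even homotopy equivalent to bi-quotients \cite{To}.
\end{example}

\begin{remark}
The metrics and integrals constructed here are smooth but not analytic. We do not
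know whether an exotic sphere other than that of Gromoll and Meyer has an
analytically integrable geodesic flow. Nor does theorem \ref{main} settle the
case of an arbitrary homotopy sphere, since the two disc bundles have to be glued
by an isometry of $N$.
\end{remark}

\end{document}
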